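\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Aa}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{THEOREM}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Embedded minimal surfaces of prescribed genus and growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
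\subjclass[2020]{Primary: 53A10; Secondary: 14D07, 03C64}

\begin{abstract}
We study complete embedded minimal surfaces in $\RR^3$ of finite total curvature whose genus and logarithmic growths are prescribed. In every genus, and with no nondegeneracy assumption, we prove that such a surface is isolated unless its Jacobian has a proper real factor that carries all of the horizontal flux. It follows that only finitely many of these surfaces have a Jacobian of Picard number one. We also prove that only finitely many are hyperelliptic, and that only finitely many have a given conformal compactification. The bounds depend only on the genus.
\end{abstract}

\maketitle

Nonflat, properly embedded minimal surfaces of finite topology in $\RR^3$ are of two kinds. Those with one end are asymptotic to helicoids, and Hoffman, Traizet and White \cite{HTW} proved that they exist in every genus. Those with $r\ge2$ ends have finite total curvature, by a theorem of Collin \cite{Collin}. Their ends are asymptotic to planes and half-catenoids, whose sizes form a vector $a\in\RR^r$ of logarithmic growths. For both kinds, the question that follows existence is to what extent the genus and the asymptotic data determine the surface.

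For $r\ge2$, the answer is known in a few cases. Schoen \cite{Schoen} proved that the catenoid is the only example with two ends, and L\'opez and Ros \cite{LR} proved that it is the only one of genus zero. Costa \cite{Costa} classified the tori with three ends. Meeks, P\'erez and Ros \cite{MPR} bounded $r$ in terms of the genus. P\'erez and Ros \cite{PR} showed that, near a \emph{nondegenerate} surface, the moduli space modulo similarities is a manifold of dimension $r-2$. Their theorem does not exclude continuous families of degenerate surfaces with the same growths. Nor does Sard's theorem, since the growths provide only $r-1$ parameters, however large the genus may be.

Our main result is the following.

\begin{THEOREM}\label{MAIN}
For every $g\ge1$ there is a number $N(g)$ with this property. Fix $a$, and consider the complete embedded minimal surfaces in $\RR^3$ of finite total curvature and genus $g$, with horizontal ends of logarithmic growths $a$. Count them up to translations and rotations about a vertical axis, and let $C$ denote the conformal compactification. Then there are at most $N(g)$ surfaces of each of the following kinds:
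\begin{enumerate}[\upshape(1)]
\item those for which $\Jac C$ has Picard number one;
\item those for which $C$ is hyperelliptic;
\item those for which $C$ is isomorphic to a given curve.
\end{enumerate}
\end{THEOREM}

Condition (1) holds whenever the only endomorphisms of $\Jac C$ are the integers, and so it holds outside a countable union of proper subvarieties of the moduli space of curves. Condition (2) holds for the Costa--Hoffman--Meeks surfaces.

This falls short of the statement one would like, namely finiteness with no condition on $C$. Theorem~\ref{DEFORM} below describes the one kind of deformation that we cannot exclude. We also prove nothing about surfaces with one end, whose Weierstrass data are not algebraic.

To prove theorem~\ref{MAIN}, we complexify a one-parameter family of surfaces and take its Zariski closure. The Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT} shows that the closure contains many infinitesimal deformations with nonzero real periods. Since the period map is isotropic, these deformations force the flux into a part of the cohomology whose Hodge structure does not move. In the three cases of the theorem, we can then make all periods constant on the Zariski closure. This produces an algebraic family of embedded surfaces, which we show is trivial.

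Several ingredients are borrowed. The symplectic point of view on the moduli space is due to P\'erez and Ros \cite{PR}. Combining the maximum principle with holomorphic deformations of constant flux goes back to \cite{LR} and \cite{MPR-Riemann}. Functional transcendence was applied to real period coordinates by Andr\'e, Corvaja, Zannier and Gao \cite{ACZ}. The hyperelliptic case uses the classical argument of Castelnuovo and de Franchis, in the spirit of Pirola \cite{Pirola}.

The paper is organized as follows. Sections~\ref{prelim} and~\ref{statements} contain the notation and the main results. In sections~\ref{isotropy}--\ref{hodge}, we locate the flux of a deformation. In section~\ref{bounding}, we make the periods constant, and in section~\ref{algebraic}, we show that families with constant periods are trivial. The proofs are completed in section~\ref{proofs}. The appendix states the results we quote from Hodge theory and o-minimal geometry.

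\section{Preliminaries}\label{prelim}

\subsection*{Weierstrass data}
Let $M$ be a connected, complete, embedded minimal surface of finite total curvature and genus $g\ge1$. We recall some standard facts; see \cite{HK}. Conformally, $M=C\setminus D$, where $C$ is compact and $D=\{p_1,\dots,p_r\}$. After a rotation, the end $p_j$ is a graph
\begin{equation}\label{ends}
 x_3=a_j\log\rho+b_j+O(1/\rho),\qquad \rho=\sqrt{x_1^2+x_2^2}.
\end{equation}
We number the ends from bottom to top. The $a_j$ are nondecreasing, have sum zero, and are not all zero. If $a_j=a_{j+1}$, then $b_j<b_{j+1}$ by the maximum principle at infinity \cite{LaRo}.

Let $\Phi=(\phi_1,\phi_2,\phi_3)$ be the holomorphic forms with $dx_k=\Re\phi_k$, and let
\[
 \alpha=\phi_1-i\phi_2,\qquad \beta=\phi_1+i\phi_2 .
\]
For one of the two orientations of $M$, the following hold.
\begin{enumerate}[(W1)]
\item The forms are holomorphic on $C\setminus D$, where $\alpha$ and $\beta$ have no common zero, and $\alpha\beta=-\phi_3^2$.
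\item If $j$ is odd, then $\alpha$ has a double pole without residue at $p_j$, and $\beta$ is holomorphic there. If $j$ is even, the roles of $\alpha$ and $\beta$ are exchanged.
\item The form $\phi_3$ has at most a simple pole at $p_j$, with residue $-a_j$.
\end{enumerate}
Let $\Nn_a$ be the set of all $(C,p_1,\dots,p_r,\Phi)$ that satisfy (W1)--(W3), each equipped with a level-$3$ structure on $C$. It is a complex algebraic variety, possibly singular, and it carries a universal family. The group $\CC^*$ acts on it by
\begin{equation}\label{action}
 (\alpha,\beta,\phi_3)\mapsto(\lambda^{-1}\alpha,\lambda\beta,\phi_3).
\end{equation}

\subsection*{Periods and flux}
We regard $H=H^1(C;\RR)$ as a subspace of $H^1(C\setminus D;\RR)$. Let $A$ be the affine space of real classes that take the value $-2\pi a_j$ on a small loop around each $p_j$. It is parallel to $H$. Put $\Aa=H\oplus H\oplus A$, and define the period map by
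\[
 \Pi=-i[\Phi]\in\Aa_\CC .
\]
Locally on $\Nn_a$, we identify the cohomology groups of the fibers by parallel transport. Then $\Pi$ is holomorphic. A section of a cohomology bundle is called \emph{flat} if it is locally constant under this identification.

A point of $\Nn_a$ is a \emph{solution} if $\Pi$ is real there. In that case, $X=\Re\int\Phi$ is a complete minimal immersion with ends of the form \eqref{ends}, and $\Pi$ is its flux $f=(f_1,f_2,f_3)$. We call $(f_1,f_2)$ the horizontal flux and $f_3$ the vertical flux. Note that $[\beta]=-\overline{[\alpha]}$ at a solution.

Let $\Ee_a$ be the set of solutions for which $X$ is an embedding with ends in the given order. For $|\lambda|=1$, the action \eqref{action} rotates the surface about a vertical axis. Thus each surface in theorem~\ref{MAIN} corresponds to finitely many circle orbits in $\Ee_a$.

\begin{lemma}\label{open-closed}
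A connected, complete minimal immersion of finite total curvature that is a smooth limit of embeddings on compact sets is an embedding. The set $\Ee_a$ is open and closed in the set of solutions.
\end{lemma}

\begin{proof}
The limit has no transverse self-intersections, so two of its sheets through a common point coincide near that point. Being proper, it is a finite covering of a properly embedded, and therefore two-sided, surface. Over a compact piece that carries the topology of that surface, the approximating sheets are disjoint normal graphs, which can be ordered by height. Hence the covering is trivial, and it has degree one.

This proves the first assertion, and shows that $\Ee_a$ is closed. Openness follows because \eqref{ends} holds locally uniformly in the parameters, and because $b_j<b_{j+1}$ whenever $a_j=a_{j+1}$.
\end{proof}

\section{The Main Theorems}\label{statements}

A \emph{deformation} is a real-analytic arc $t\mapsto x(t)$ in $\Ee_a$. It is \emph{trivial} if it stays in one circle orbit. We write $C_t$ for its curves and $f(t)$ for its flux, and we identify the cohomology groups along the arc.

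\begin{THEOREM}\label{DEFORM}
Let $x(t)$ be a nontrivial deformation. Then the vertical flux $f_3(t)$ is constant, and there is a subspace $K\subset H$, independent of $t$, with the following properties:
\begin{enumerate}[\upshape(1)]
\item $K$ is the image of an idempotent $e\in\End(\Jac C_t)\otimes\RR$ that is self-adjoint for the intersection form.
\item The horizontal fluxes $f_1(t)$ and $f_2(t)$ lie in $K$.
\item The Hodge decomposition of $K_\CC$ does not depend on $t$.
\item $4\le\dim K\le 2g-2$.
\end{enumerate}
Furthermore, the curves $C_t$ are not all isomorphic, and they are not all hyperelliptic.
\end{THEOREM}

We also obtain the dimension bound of P\'erez and Ros with nondegeneracy replaced by a condition on the conformal type.

\begin{corollary*}
Suppose that $\Jac C$ has Picard number one. Then, near $M$, the space of complete embedded minimal surfaces of finite total curvature with genus $g$ and $r$ ends has dimension at most $r-2$ modulo similarities.
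\end{corollary*}

\begin{remark}
The sum of two minimal surfaces, in the sense of Rosenberg and Toubiana \cite{RT}, is defined on the fiber product of their Gauss maps. Rotating one summand gives a family with constant growths whose flux lies in two fixed factors of the Jacobian. Such sums have branch points in general, so they are not counterexamples to finiteness. They do show how the situation in theorem~\ref{DEFORM} can arise. We make no use of this remark.
\end{remark}

\section{The period map is isotropic}\label{isotropy}

For $u,v\in H_\CC^3$, let
\[
 \Omega(u,v)=\sum_{k=1}^3\int_C u_k\wedge v_k .
\]
If $*$ is the Hodge star on harmonic forms, then $\Omega(u,*u)=\|u\|^2$ for real $u$.

\begin{lemma}\label{isotropic}
For every holomorphic map from a polydisk to $\Nn_a$, any two partial derivatives of $\Pi$ satisfy $\Omega(\partial_1\Pi,\partial_2\Pi)=0$.
\end{lemma}

\begin{proof}
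By (W2), there is a coordinate $z$ near $p_j$, holomorphic in the parameters, in which the polar one of $\alpha$ and $\beta$ equals $d(1/z)$. Choose a smooth trivialization of the family of curves that preserves these coordinates. Then $\Phi$ becomes a family of closed forms on a fixed surface, and its polar parts are independent of the parameters. Thus each $\partial_l\Phi$ is a smooth closed form on $C$ that represents $i\,\partial_l\Pi$.

Away from $D$, write $\Phi=n\,\zeta$ locally, where $\zeta$ is a nonvanishing form of type $(1,0)$ and $n$ has values in $\CC^3$. Then $n\cdot n=0$ by (W1), and so $n\cdot\partial_ln=0$. Since $\partial_l\Phi=(\partial_ln)\zeta+n\,\partial_l\zeta$, each of the four terms in $\sum_k\partial_1\phi_k\wedge\partial_2\phi_k$ vanishes pointwise.
\end{proof}

\section{Complexifying a deformation}\label{complexify}

In sections~\ref{complexify}--\ref{bounding}, we fix a nonconstant deformation $x(t)$.

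Let $\overline{\Nn}_a$ be the complex conjugate variety. Its point $\bar x$ represents the conjugate curve, with the conjugate forms. This curve has the same underlying smooth surface as the curve of $x$, and we keep the same form $\Omega$ on its cohomology. On $\Nn_a\times\overline\Nn_a$ there are two holomorphic period maps,
\[
 \Pi^+(x,\bar y)=\Pi(x),\qquad \Pi^-(x,\bar y)=\overline{\Pi(y)}.
\]
Both are isotropic by lemma~\ref{isotropic}.

The arc $\gamma(t)=(x(t),\overline{x(t)})$ extends holomorphically to complex $t$. Let $Z$ be its Zariski closure. Then $Z$ is irreducible, and every subinterval of the real arc is Zariski dense in $Z$. We shrink the interval so that $\gamma$ lies in the smooth locus of $Z$.

Over that locus, the two families of punctured curves define a variation of mixed Hodge structure $\VV=\VV^+\oplus\VV^-$. Along $\gamma$, each summand is $H^1(C\setminus D)$. Let $S$ be a connected finite \'etale cover of the smooth locus on which the Zariski closure $G$ of the monodromy group is connected. We lift $\gamma$ to $S$, where it is still Zariski dense, and we take a base point $s_0=\gamma(t_0)$. For real $t$,
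\begin{equation}\label{closing}
 \Pi^+(\gamma(t))=\Pi^-(\gamma(t))=f(t).
\end{equation}

Let $\fg$ be the Lie algebra of $G$, and write its elements as pairs $\xi=(\xi^+,\xi^-)$. The monodromy fixes residues and preserves the intersection form. Hence $\xi^\pm$, acting componentwise, is an affine vector field on $\Aa_\CC$ whose linear part preserves $\Omega$.

\begin{proposition}\label{identity}
For all real $t$ outside a discrete set, the flux $f=f(t)$ satisfies
\begin{equation}\label{star}
 \Omega(\xi^+f,\eta^+f)=\Omega(\xi^-f,\eta^-f)\qquad\text{for all }\xi,\eta\in\fg .
\end{equation}
\end{proposition}

\begin{proof}
Let $P\to S$ be the period torsor (see theorem~\ref{AS}). Near $s_0$, we write its points as pairs $(s,h)$ with $h\in G$, the leaves being the sets on which $h$ is constant. The formulas
\[
 F^\pm(s,h)=h^\pm\,\Pi^\pm(s)
\]
define regular algebraic functions on $P$, since $\Phi$ is an algebraic section of the de Rham bundle. Let $V$ be the Zariski closure in $P$ of the arc $(\gamma(t),1)$. It is irreducible, and \eqref{closing} shows that $F^+=F^-$ on $V$. Call this function $F$.

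The connection on $P$ is algebraic. Thus there is a dense Zariski open set of smooth points of $V$ on which the map $(s,h)\mapsto h$ has constant rank $k$. This set contains $(\gamma(t),1)$ for all $t$ outside a discrete set. Near such a point, the leaf $h=1$ meets $V$ in a submanifold of codimension $k$. That submanifold contains the arc, so its projection to $S$ is Zariski dense. By theorem~\ref{AS}, $k=\dim G$.

Consequently, for each $\xi\in\fg$, there is a vector $v_\xi=(\dot s_\xi,\xi)$ tangent to $V$ at $(\gamma(t),1)$. Differentiating $F=h^\pm\Pi^\pm$ gives
\begin{equation}\label{derivative}
 d\Pi^\pm(\dot s_\xi)=dF(v_\xi)-\xi^\pm f .
\end{equation}

First we apply isotropy to $\dot s_\xi$ and $\gamma'(t)$. By \eqref{closing} and \eqref{derivative},
\[
 \Omega\bigl(dF(v_\xi)-\xi^\pm f,\,f'\bigr)=0
\]
for both signs, and so $\Omega(\xi^+f-\xi^-f,f')=0$. The linear part of $\xi^+-\xi^-$ preserves $\Omega$, so there is a quadratic polynomial $m_\xi$ on $\Aa_\CC$ whose differential at $u$ is $\Omega(\xi^+u-\xi^-u,\cdot)$. We have shown that $m_\xi(f(t))$ is constant. By Zariski density, $m_\xi\circ F$ is constant on all of $V$. Therefore
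\begin{equation}\label{moment}
 \Omega\bigl(\xi^+f-\xi^-f,\,dF(v_\eta)\bigr)=0\qquad\text{for all }\xi,\eta\in\fg .
\end{equation}

Now we apply isotropy to $\dot s_\xi$ and $\dot s_\eta$. For both signs,
\[
 \Omega\bigl(dF(v_\xi)-\xi^\pm f,\ dF(v_\eta)-\eta^\pm f\bigr)=0 .
\]
Subtract one equation from the other. The term that is quadratic in $dF$ cancels, and the terms that are linear in $dF$ vanish by \eqref{moment}. What remains is \eqref{star}.
\end{proof}

\section{The flux and the Hodge structure}\label{hodge}

The two sides of \eqref{star} come from opposite complex structures. We now choose $\eta$ so that they have opposite signs. From here on, $C_s$, $\alpha$, $\beta$ and $\phi_3$ refer to the image of $s\in S$ in the first factor $\Nn_a$.

\begin{proposition}\label{unitary}
There is a flat real subbundle $K\subset H$ over $S$ with the following properties:
\begin{enumerate}[\upshape(i)]
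\item $K$ is the image of a flat, self-adjoint idempotent $e$ that belongs to $\End(\Jac C_s)\otimes\RR$ for every $s$.
\item $K_\CC=U\oplus\overline U$, where $U$ is a flat subbundle of $H^{1,0}$.
\item $[\alpha]$ and $[\beta]$ are sections of $K_\CC$, and $[\phi_3]$ is flat.
\item If $G$ acts trivially on the subbundle $H$ of $\VV^+$, then $K=H$.
\end{enumerate}
\end{proposition}

\begin{proof}
For real $t$, we have $H^1(C_t\setminus D;\RR)=H\oplus I_t$, where $I_t$ consists of the real classes represented by meromorphic forms with at most simple poles at $D$. This splits the mixed Hodge structure on both $\VV^+$ and $\VV^-$, and $f_3(t)\in I_t$. Define operators $Y_t$ and $J_t$ on $\VV$ by
\[
 Y_t^\pm=\begin{cases}0&\text{on }H,\\ 1&\text{on }I_t,\end{cases}
 \qquad\qquad
 J_t^\pm=\begin{cases}\pm*_t&\text{on }H,\\ 0&\text{on }I_t.\end{cases}
\]
On classes of type $(p,q)$, they act by $p+q-1$ and $i(q-p)$, respectively.

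By theorem~\ref{fixed}(a), the image $\fg_0$ of $\fg_\RR$ in $\End(H\oplus H)$ is semisimple. The kernel of the action of $G$ on $H\oplus H$ is unipotent. Hence $G$ has no nontrivial characters, and by Chevalley's theorem, $\fg$ is the annihilator of the $G$-invariant tensors. Theorem~\ref{fixed}(b) says that $Y_t$ and $J_t$ preserve the spaces of invariant tensors, and that their action there does not depend on $t$. It follows that
\begin{equation}\label{normalize}
 [Y_t,\fg]\subset\fg,\qquad [J_t,\fg]\subset\fg,\qquad \frac{dJ_t}{dt}\in\fg .
\end{equation}

Fix a $t$ for which \eqref{star} holds, and write $J=J_t$. The eigenspaces of $\operatorname{ad}Y_t$ give a decomposition $\fg_\RR=\fl\oplus\fu$. Here $\fu$ kills $H\oplus H$, while $\fl$ kills $I_t\oplus I_t$ and is identified with $\fg_0$. In turn, $\fl=\fk\oplus\fp$, where $\fk$ commutes with $J$ and $\fp$ anticommutes with $J$.

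If $\xi\in\fu$, then $[J,\xi]=J\xi$. If $\xi\in\fp$, then $[J,\xi]=2J\xi$. In either case, $\eta=J\xi$ belongs to $\fg$, and $\eta^\pm f=\pm*\xi^\pm f$. With this choice, \eqref{star} reads
\[
 \|\xi^+f\|^2=-\|\xi^-f\|^2 .
\]
Hence
\begin{equation}\label{killed}
 \xi^+f=0\qquad\text{for all }\xi\in\fu\oplus\fp .
\end{equation}

{\bf The vertical flux.} Since $\fl$ kills $I_t$, equation \eqref{killed} shows that all of $\fg^+$ kills $f_3(t)$. Differentiating $J_t^+f_3(t)=0$ and using \eqref{normalize}, we get $*f_3'(t)=0$. Thus $f_3$ is a constant, $G$-invariant class. It defines a flat algebraic section over $S$ that agrees with $-i[\phi_3]$ along $\gamma$, and therefore everywhere.

{\bf The horizontal flux.} The space $\fn=\fp+[\fp,\fp]$ is an ideal of $\fg_0$. A semisimple Lie algebra has finitely many ideals, so one ideal $\fn$ occurs for uncountably many $t$. Let
\[
 K=\{u\in H:\fn^+u=0\}.
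\]
This subspace is $G$-invariant, and (iv) is clear. By \eqref{killed} and analyticity, $f_1(t)$ and $f_2(t)$ lie in $K$ for all $t$. Zariski density now gives (iii).

The decomposition $H=K\oplus\fn^+H$ is orthogonal for the intersection form, and it is preserved by the algebra $\mathcal A=\End(H)^G$. Thus the projection $e$ onto $K$ is self-adjoint and central in $\mathcal A$. The algebra $\mathcal A$ is semisimple and defined over $\mathbf Q$. For every $s$, theorem~\ref{fixed}(b) shows that $\operatorname{ad}*_s$ is a derivation of $\mathcal A$, so it kills the center. The center is therefore spanned by rational Hodge endomorphisms. This proves (i).

Finally, choose a $t$ that gives rise to $\fn$. The complementary ideal of $\fg_0$ is stable under $\operatorname{ad}J_t$ and meets $\fp$ trivially, so it commutes with $J_t$. Hence $e*_t$ belongs to $\mathcal A$. It has type $(0,0)$ at $\gamma(t)$, and so it has type $(0,0)$ at every $s$ by theorem~\ref{fixed}(b). Its $(-i)$-eigenspace $U$ is therefore flat and stable under every $*_s$. Since $*_t=-i$ on $U$ and $S$ is connected, $*_s=-i$ on $U$ for every $s$. This proves (ii).
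\end{proof}

By (ii), the Hodge metric on $K_\CC$ is flat.

\section{Bounding the horizontal periods}\label{bounding}

The forms $\alpha$ and $\beta$ have double poles, so their periods need not be bounded on $S$. We control the product of the periods by using the equation $\alpha\beta=-\phi_3^2$.

\begin{proposition}\label{bounded}
Suppose that $\dim U\le1$, or that $K=H$, or that all the curves $C_s$ are hyperelliptic. Then $\sigma=[\alpha]\otimes[\beta]$ is a flat section of $K_\CC\otimes K_\CC$.
\end{proposition}

\begin{proof}
We may assume that $U\ne0$. Let $B$ be a smooth connected algebraic curve mapping to $S$. It suffices to show that $\|\sigma\|$ is bounded near each puncture of every such $B$. Indeed, $\Delta\|\sigma\|^2=4\|\sigma'\|^2$ in a flat unitary frame, and bounded subharmonic functions on $B$ are constant.

After a finite base change near a puncture, the family extends to a family of stable pointed curves $C_\tau$ over a disk $|\tau|<1$. We call a cycle \emph{regular} if it lies in the smooth part of $C_0\setminus D$. Regular cycles can be moved into the nearby fibers. The monodromy is a product of positive Dehn twists about the vanishing cycles, so it is unipotent. On $K$ it is also unitary, and hence trivial. By the Picard--Lefschetz formula, every class in $K$ vanishes on the vanishing cycles.

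Consider the vector bundle over the disk whose fiber consists of the sections of the dualizing sheaf of $C_\tau$ with at most simple poles at $D$. On $C_0$, such a section is determined by its periods over regular cycles. The same is then true for small $\tau$. Hence a section over the punctured disk whose regular periods are constant extends holomorphically to $\tau=0$, and its limit is nonzero unless the section is zero. This applies to $\phi_3$, and to each flat section $\omega$ of $U$. The limit $\omega_0$ has no residues, so it is holomorphic on the normalization of $C_0$.

\smallskip
{\bf Claim.} {\em There is a component $\Sigma$ of $C_0$ such that $\omega\mapsto\omega_0|_\Sigma$ is injective on $U$.}
\smallskip

If $\dim U=1$, this is clear.

If $K=H$, then all vanishing cycles are homologically trivial in $C_\tau$. The Hodge structure of $C_\tau$ is constant, and it is the orthogonal sum, over the integers, of the Hodge structures of the components of $C_0$. The Jacobian of a smooth curve is not a nontrivial product of principally polarized abelian varieties. Thus only one component has positive genus, and we take it to be $\Sigma$.

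Suppose that the curves are hyperelliptic and that $g\ge2$. Choose $\omega$ and $\Sigma$ with $\omega_0|_\Sigma\ne0$. Then $\Sigma$ has positive genus, so it survives in the stable model of the unpointed curves. The hyperelliptic involution $\iota$ extends to that model. It acts by $-1$ on holomorphic forms, so it preserves $\Sigma$.

Let $\omega'$ be a flat section of $U$ with $\omega'_0|_\Sigma=0$. Choose a smooth point $p\in\Sigma$ with $\omega_0(p)\neq0$, and a path in the smooth part of $\Sigma$ from $\iota p$ to $p$. Integrating along nearby paths in the fibers gives holomorphic functions
\[
 u(q)=\int_{\iota q}^q\omega,\qquad u'(q)=\int_{\iota q}^q\omega'
\]
near $p$ in the total space. Since $\omega$ and $\omega'$ have constant periods, $du$ and $du'$ extend to holomorphic forms on the total space over any small disk that avoids $\tau=0$. Both change sign under $\iota$. Thus $(du\wedge du')/d\tau$ is an $\iota$-invariant holomorphic $1$-form on each smooth fiber, and so it is zero. In the coordinates $(u,\tau)$ near $p$, this says that $u'$ depends only on $u$. But $u'$ is constant where $\tau=0$. Hence $u'$ is constant and $\omega'=0$. This proves the claim.

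By the claim, a class in $K_\CC=U\oplus\overline U$ is determined by its periods over the regular cycles in $\Sigma$. Let $k$ and $l$ be the orders of the meromorphic forms $\alpha$ and $\beta$ along $\Sigma$. Their periods over those cycles are $O(|\tau|^k)$ and $O(|\tau|^l)$, respectively. Since $\phi_3$ is holomorphic at $\tau=0$ and $\alpha\beta=-\phi_3^2$, we have $k+l\ge0$. Therefore
\[
 \|\sigma\|=\|[\alpha]\|\,\|[\beta]\|=O(|\tau|^{k+l})=O(1).\qedhere
\]
\end{proof}

\section{Algebraic families of embedded surfaces}\label{algebraic}

\begin{proposition}\label{liouville}
Let $S$ be a smooth connected variety, and let $S\to\Nn_a$ be a morphism along which $\Pi$ is flat. If one point of $S$ maps to $\Ee_a$, then all of them do, and the corresponding surfaces are translates of each other.
\end{proposition}

\begin{proof}
A flat section that is real at one point is real everywhere. Thus the image consists of solutions, and it lies in $\Ee_a$ by lemma~\ref{open-closed}. Any two points of $S$ lie on an irreducible algebraic curve, so we may assume that $S$ is a curve.

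We first show that the Gauss curvature $\kappa$ of the surfaces is uniformly bounded near each puncture of $S$. As before, we pass to a stable family $C_\tau$. Suppose that $\tau_n\to0$ and that
\[
 \Lambda_n=\max_{M_{\tau_n}}|\kappa|^{1/2}\to\infty .
\]
Translate a point of maximum curvature to the origin, and dilate by $\Lambda_n$. The total curvature is the same for all $n$, so a subsequence converges to a nonflat complete minimal immersion of finite total curvature. By lemma~\ref{open-closed}, the limit is embedded. It therefore has an end of nonzero growth, and a loop $c$ around that end has nonzero flux.

Let $c_n$ be the corresponding loop on $M_{\tau_n}$. Its flux is nonzero and tends to $0$. The limit end contains annuli of arbitrarily large modulus that are homotopic to $c$, so the extremal length of $c_n$ tends to $0$. For large $n$, it follows that $c_n$ is homotopic to a vanishing cycle or to a loop around a point of $D$. But there are only finitely many such classes, and their fluxes are independent of $\tau$ because $\Pi$ is flat. This contradiction proves the curvature bound.

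Now let $\nu=\phi_3/\alpha$ be the Gauss map, and let $q=d\nu/\alpha$. These are meromorphic functions on each fiber, and
\[
 \kappa=-\frac{16\,|q|^2}{(1+|\nu|^2)^4}.
\]
Fix $w\in\CC^*$. The divisor $\nu=w$ avoids $D$ and the zeros of $\alpha$. The elementary symmetric functions of the values of $q$ on this divisor are holomorphic functions on $S$. By the curvature bound, they are bounded, and hence constant.

Thus the plane curve traced by $(\nu,q)$ is the same for every member of the family. Any two members then contain open pieces with the same Weierstrass data $\nu$ and $\alpha=d\nu/q$. By unique continuation, they differ by a translation.
\end{proof}

\section{The proofs of theorems~\ref{MAIN} and~\ref{DEFORM}}\label{proofs}

\begin{proof}[Proof of theorem~\ref{DEFORM}]
Let $S$, $K$ and $U$ be as in sections~\ref{complexify} and~\ref{hodge}. Proposition~\ref{unitary} gives the constancy of $f_3$ and assertions (1)--(3) on a subinterval. By analyticity, they hold for all $t$.

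We claim that the deformation is trivial if $\sigma=[\alpha]\otimes[\beta]$ is flat. Suppose first that $\sigma\ne0$. Then $[\alpha]$ spans a flat line bundle, which is trivial because $G$ has no nontrivial characters. Hence there is a regular function $\lambda:S\to\CC^*$, with $\lambda(s_0)=1$, such that $\lambda^{-1}[\alpha]$ and $\lambda[\beta]$ are flat. Since $[\beta]=-\overline{[\alpha]}$ along the real arc, $|\lambda|=1$ there. If instead $\sigma=0$, then $[\alpha]$ and $[\beta]$ both vanish along the real arc, and so on $S$. In that case we take $\lambda=1$.

Applying \eqref{action} with this function $\lambda$, we get a morphism $S\to\Nn_a$ along which $\Pi$ is flat. By proposition~\ref{liouville}, its surfaces are translates of each other. Thus $x(t)$ stays in one circle orbit for $t$ near $t_0$, and by analyticity, for all $t$. This proves the claim.

For a nontrivial deformation, then, none of the hypotheses of proposition~\ref{bounded} can hold. In particular, $\dim U\ge2$ and $K\ne H$, which gives (4). If all the $C_t$ were hyperelliptic, then all the $C_s$ would be, by Zariski density. If all the $C_t$ were isomorphic, then the family $C_s$, with its level structure, would be constant, and proposition~\ref{unitary}(iv) would give $K=H$. Both are impossible.
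\end{proof}

\begin{proof}[Proof of theorem~\ref{MAIN}]
By \cite{MPR}, $r$ is bounded in terms of $g$, so we may fix $r$. Let $\Nn$ and $\Ee$ be the unions of the sets $\Nn_a$ and $\Ee_a$ over all $a\in\RR^r$. The set $\Nn$ and its universal family are semialgebraic.

We first show that $\Ee$ is definable in the o-minimal structure $\RR_{\rm an,exp}$. By Hardt's theorem \cite{vdD}, $\Nn$ is a finite union of semialgebraic sets over which the family $C\setminus D$ is semialgebraically trivial. In each model fiber, choose finitely many semialgebraic loops that generate the homology, and a semialgebraic family of paths joining a base point to every other point. By theorem~\ref{definable}, the integrals of $\Re\Phi$ along these loops and paths are definable. The vanishing of the real periods, the injectivity of $X$, and the order of the ends are first-order conditions on those integrals. Hence $\Ee$ is definable.

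Let $W$ be all of $\Nn$ in case (1), the hyperelliptic locus in case (2), and the locus where $C$ is the given curve in case (3). The sets $\Ee_a\cap W$ form a definable family, with $a$ and the given curve as parameters. By o-minimality, the number of their connected components is bounded in terms of $g$ and $r$. It therefore suffices to show that the circle orbit of each surface to be counted is a connected component of $\Ee_a\cap W$.

By lemma~\ref{open-closed}, $\Ee_a\cap W$ is locally a real-analytic set. If the orbit of $x$ is not a component, the curve selection lemma gives a nontrivial deformation in $\Ee_a\cap W$ with $x(0)=x$. In cases (2) and (3), this contradicts the last sentence of theorem~\ref{DEFORM}. In case (1), that theorem gives a self-adjoint element of $\End(\Jac C)\otimes\RR$ that is not a scalar. The dimension of the space of self-adjoint elements is the Picard number, so we again have a contradiction.
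\end{proof}

\begin{proof}[Proof of the corollary]
Let $x\in\Ee$ represent $M$. Rotations and dilations account for two dimensions, so we must show that $\dim_x\Ee\le r$. If not, then every small neighborhood of $x$ contains a connected real-analytic cell $T\subset\Ee$ of dimension greater than $r$ that has $x$ in its closure.

The growths have only $r-1$ degrees of freedom. Thus, on an open subset of $T$, the fibers of the growth map are manifolds of dimension at least two, and every point lies on a nontrivial deformation. By theorem~\ref{DEFORM}, the Jacobian at each such point has a rational self-adjoint endomorphism that is not a scalar.

There are only countably many rational endomorphisms of $H$. By Baire's theorem, one of these commutes with $*$ on an open subset of $T$. It then does so on all of $T$ by analyticity, and at $x$ by continuity. This contradicts the hypothesis on the Picard number.
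\end{proof}

\appendix
\section{Auxiliary results}

Let $S$ be a smooth connected complex variety. Let $\VV$ be a direct sum of first cohomology bundles of algebraic families of punctured curves over $S$. It is an admissible, graded-polarizable variation of integral mixed Hodge structure. Algebraic de Rham cohomology gives $\VV$ an algebraic structure in which the connection has regular singularities. In particular, flat global sections of tensor constructions on $\VV$ are algebraic. Suppose that the Zariski closure $G$ of the monodromy group is connected.

\begin{theorem}[Deligne \cite{Deligne}, Steenbrink--Zucker \cite{SZ}; see also \cite{Andre}]\label{fixed}
\leavevmode
\begin{enumerate}[\upshape(a)]
\item The image of $G$ in the automorphism group of the weight-one part of $\VV$ is semisimple.
\item In each $\VV^{\otimes m}\otimes(\VV^*)^{\otimes n}$, the $G$-invariant tensors form a mixed Hodge substructure of every fiber, and this structure does not depend on the point of $S$.
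\end{enumerate}
\end{theorem}

Fix $s_0\in S$. Parallel transport along all paths to $s_0$ defines a leaf $L$ in the bundle of linear isomorphisms $\VV_s\to\VV_{s_0}$. The Zariski closure $P$ of $L$ is called the \emph{period torsor}.

\begin{theorem}[Bakker--Tsimerman {\cite[theorem~1.1 and section~2]{BT}}]\label{AS}
The variety $P$ is an algebraic principal $G$-bundle over $S$, with an algebraic flat connection of which $L$ is a leaf. Let $V\subset P$ be an algebraic subvariety, and let $Q$ be an irreducible analytic component of $V\cap L$. If
\[
 \dim V-\dim Q<\dim G,
\]
then the projection of $Q$ to $S$ lies in a proper algebraic subvariety of $S$.
\end{theorem}

\begin{theorem}[Comte--Lion--Rolin; see Cluckers--Miller \cite{CM}]\label{definable}
Let $h(y,u)$ be a semialgebraic function that is integrable in $u\in[0,1]$ for every $y$. Then $y\mapsto\int_0^1h(y,u)\,du$ is definable in $\RR_{\rm an,exp}$.
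\end{theorem}

\end{document}
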